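\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.0in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ceil}[1]{\lceil #1 \rceil}
\newcommand{\floor}[1]{\lfloor #1 \rfloor}
\newcommand{\spread}{\operatorname{spread}}
\newcommand{\Szemeredi}{Szemer\'{e}di}

\begin{document}

\title{Lower Bounds on Point-Curve Incidences\\ via Polynomial Slopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A family of plane curves has \emph{$k$ degrees of freedom and multiplicity type $s$} if any two of its curves meet in at most $s$ points and at most $s$ of its curves pass through any $k$ points. Pach and Sharir proved in 1998 that $m$ points and $n$ such curves have $O(m^{k/(2k-1)}n^{(2k-2)/(2k-1)}+m+n)$ incidences. It has been open whether these exponents can be improved for $k\ge 3$. When $m=n$, no curves with boundedly many pairwise intersections were known to beat the exponent $4/3$ achieved by lines.

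We adapt to this problem a recursion that Wellman and Pettie used to build long Davenport-Schinzel sequences. Each curve is assigned a polynomial, whose values are the slopes of the curve at the successive stages of the recursion. Every stage multiplies the number of incidences, but the number of intersections between two curves grows only at the few stages that lie near a root of the difference of their polynomials.

We show that the Pach-Sharir exponents are optimal for every $k$. For each $\epsilon>0$ there is a constant $s$ for which the bound is attained up to a factor $O(n^\epsilon)$, for all $m$ and $n$. In particular, $n$ points and $n$ curves that pairwise meet at most $t$ times can have $n^{3/2-\epsilon}$ incidences, where $t$ depends only on $\epsilon$. The exponent $4/3$ is already exceeded when $t=200$.
\end{abstract}

\section{Introduction}

In 1983 \Szemeredi{} and Trotter~\cite{ST83} proved that $m$ points and $n$ lines in the plane have $O(m^{2/3}n^{2/3}+m+n)$ incidences, and this is sharp. Pach and Sharir~\cite{PS98} extended the upper bound to curves that obey only combinatorial constraints. A family of simple curves is \emph{$t$-intersecting} if any two of its members have at most $t$ common points. It has \emph{$k$ degrees of freedom and multiplicity type $s$} if it is $s$-intersecting and at most $s$ of its members pass through any $k$ distinct points of the plane. We study the extremal functions
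\[
I_t(m,n) \qquad\mbox{and}\qquad I_{k,s}(m,n),
\]
the maximum number of incidences between $m$ points and a family of $n$ curves of the first and second kind, respectively.

Their order of growth is known for $t=1$ and for $k=2$, where lines are extremal. For all larger $t$ and $k$ there has been a polynomial gap between the upper and lower bounds.

\subsection{Upper Bounds}

The following theorem builds on work of Clarkson, Edelsbrunner, Guibas, Sharir, and Welzl~\cite{CEGSW90} and on Sz\'{e}kely's crossing number argument~\cite{Szekely97}.

\begin{theorem}[Pach and Sharir~\cite{PS98}]\label{thm:PS}
For fixed $k\ge 2$ and $s\ge 1$,
\[
I_{k,s}(m,n) = O\left(m^{\frac{k}{2k-1}}\,n^{\frac{2k-2}{2k-1}} + m + n\right).
\]
\end{theorem}

The exponents depend on $k$ alone, and $s$ affects only the leading constant. A $t$-intersecting family has $t+1$ degrees of freedom and multiplicity type $t$, so
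\begin{equation}\label{eqn:ub}
I_t(n,n) = O\left(n^{\frac{3t+1}{2t+1}}\right) = O\left(n^{\frac32-\frac{1}{4t+2}}\right).
\end{equation}

Better exponents are known for special families, such as circles~\cite{ANPPSS04,MT06,JJMT25} and algebraic curves of bounded degree~\cite{SZ17}. For the latter, Sharir and Zahl~\cite{SZ17} obtain an exponent below $7/5$ when $m=n$, whatever the degree. These proofs first cut the curves into a subquadratic number of 1-intersecting arcs, which is impossible for general 3-intersecting curves~\cite{TT98}.

\subsection{Lower Bounds}

The lower bound $I_t(n,n)=\Omega(n^{4/3})$ comes from lines. In Elekes's version of the construction~\cite{Elekes02}, the lines $y=ax+c$ with small integer coefficients are drawn through a tall, thin grid. Suk and Zhou~\cite[Section 5]{SukZhou26} record that $\Omega(n^{4/3})$ is still the best known lower bound for every $t\ge 2$, and they ask whether the truth is closer to it or to~(\ref{eqn:ub}). The tightness of the Pach-Sharir bound is also stated as an open problem in~\cite{Divisions26}.

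\subsection{Large-order Davenport-Schinzel Sequences}

Our starting point is a construction of Wellman and Pettie~\cite{WP18} for a different problem, that of finding long sequences in which no two symbols alternate too often. They identify the symbols with low-degree polynomials, and they concatenate copies of a smaller sequence, one for each evaluation $(x,v)$, on the symbols that take the value $v$ at $x$. Two polynomials agree in few places, which is the property behind Reed-Solomon codes~\cite{RS60}. Each stage of the recursion therefore multiplies the length by far more than it multiplies the number of alternations.

In their construction the number of alternations still grows with every stage. We need about $\log n$ stages and can afford only a constant number of intersections. We get this by changing what the polynomials are evaluated at: \emph{the evaluation points are the stages themselves}. The curve with polynomial $P$ is built by concatenating translated copies, and $P(j)$ sets the translation used at stage $j$. A pair of curves then pays only at the stages where their polynomials nearly agree.

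\subsection{Summary and New Results}

We prove three lower bounds.
\begin{itemize}
\item $I_{200}(n,n)=\Omega(n^{1.341})$. To our knowledge this is the first lower bound with an exponent above $4/3$ for any fixed $t$.

\item $I_t(n,n)=\Omega(n^{3/2-O((\log t)^{-1/3})})$. Together with~(\ref{eqn:ub}), this shows that the extremal exponent tends to $3/2$ as $t\to\infty$. Thus, for large $t$, the upper bound is the one that is closer to the truth, and the $7/5$ bound for algebraic curves does not extend to $t$-intersecting curves.

\item For every $k\ge2$ and $\epsilon>0$ there is an $s$ such that, for all $m$ and $n$,
\[
I_{k,s}(m,n) = \Omega\left(m^{\frac{k}{2k-1}}\,n^{\frac{2k-2}{2k-1}-\epsilon}+m+n\right).
\]
Thus Theorem~\ref{thm:PS} admits no power saving that is independent of $s$, for any $k$ and any relation between $m$ and $n$.
\end{itemize}
The constant $s$ in the last result grows as $\epsilon$ shrinks. We do not determine the exponent of $I_t(n,n)$ for any single $t\ge 2$.

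\subsection{Overview of the Paper}

Section~\ref{sect:sequences} reduces the drawing of curves to a question about integer sequences, and recasts Elekes's construction as a recursion. Section~\ref{sect:slopes} introduces polynomial slopes and bounds the number of crossings. The bounds on $I_t(n,n)$ are proved in Section~\ref{sect:intersecting}, and the bound on $I_{k,s}(m,n)$ in Section~\ref{sect:freedom}. Section~\ref{sect:conclusion} lists some open problems.

We write $[N]=\{0,1,\ldots,N-1\}$. Logarithms are base 2, and implied constants may depend on every parameter other than $m$, $n$, and the number $r$ of stages.

\section{From Sequences to Curves}\label{sect:sequences}

We describe a curve by listing its heights above the integers $0,1,\ldots,G-1$. Two curves will meet only where the difference of their sequences vanishes or changes sign.

\begin{definition}
Let $Z=(Z(0),\ldots,Z(G-1))$ be a real sequence. A \emph{crossing of $Z$ at height $c\in\mathbb{R}$} is an index $x\in[G-1]$ such that $c$ lies in the closed interval with endpoints $Z(x)$ and $Z(x+1)$. Let $\chi(Z)$ be the maximum, over all $c$, of the number of crossings at height $c$. Define
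\[
\chi^+(Z)=\chi(-\infty,Z,+\infty), \qquad \chi^-(Z)=\chi(+\infty,Z,-\infty),
\]
where one infinite term has been attached to each end of $Z$. Let $\spread(Z)=\max Z-\min Z$.
\end{definition}

None of these quantities changes when a constant is added to $Z$. Moreover, $\chi^\pm(Z)\ge 1$ and $\chi(Z)\le\chi^\pm(Z)\le\chi(Z)+2$.

\begin{lemma}\label{lem:draw}
Let $Y_1,\ldots,Y_n$ be integer sequences of length $G\ge 2$. Suppose that $Y_i-Y_{i'}$ has at most $\tau$ crossings at height $0$ whenever $i\neq i'$. Then there are continuous functions $\gamma_1,\ldots,\gamma_n$ on the real interval $[0,G-1]$ such that
\begin{enumerate}
\item $\gamma_i(x)=Y_i(x)$ for all $x\in[G]$,
\item any two of their graphs meet in at most $2\tau$ points, and
\item no three of their graphs meet at a point with non-integer abscissa.
\end{enumerate}
\end{lemma}

\begin{proof}
For distinct numbers $\eta_1,\ldots,\eta_n\in(0,1)$, define
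\[
\gamma_i(x+z) = (1-z)Y_i(x)+zY_i(x+1)+\eta_i z(1-z), \qquad x\in[G-1],\ 0\le z\le 1.
\]
On each interval $[x,x+1]$ the difference $\gamma_i-\gamma_{i'}$ is a polynomial of degree exactly 2, so it has at most two zeros there. Suppose $x$ is not a crossing of $Y_i-Y_{i'}$ at height 0. Then the values of $Y_i-Y_{i'}$ at $x$ and $x+1$ are nonzero integers of the same sign. Since $|\eta_i-\eta_{i'}|z(1-z)<1$, there is no zero in $[x,x+1]$. This proves (1) and (2).

For (3), choose the $\eta_i$ one at a time. The earlier graphs have finitely many intersection points, and each one with non-integer abscissa rules out only one value of $\eta_i$.
\end{proof}

All our sequences are built with a single operation. Fix an integer $L\ge 3$. For a sequence $Z$ and a real number $\delta$, let
\[
Z\ast\delta = Z\cdot(Z+\delta)\cdot(Z+2\delta)\cdots(Z+(L-1)\delta)
\]
be the concatenation of $L$ translated copies of $Z$. This operation always multiplies the length by $L$. It creates no new crossings if the copies do not overlap in height.

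\begin{lemma}\label{lem:concat}
Let $Z'=Z\ast\delta$.
\begin{enumerate}
\item For any $\delta$ and either sign, $\chi^\pm(Z')+2\le L(\chi(Z)+2)$.
\item If $\delta>\spread(Z)$ then $\chi^+(Z')\le\chi^+(Z)$. If $\delta<-\spread(Z)$ then $\chi^-(Z')\le\chi^-(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
At any height there are at most $\chi(Z)$ crossings inside each copy, at most $L-1$ between consecutive copies, and at most two that involve an infinite term. Hence $\chi^\pm(Z')+2\le L\chi(Z)+L+3$, which gives (1) because $L\ge3$.

For (2), suppose $\delta>\spread(Z)$; the other case is symmetric. The \emph{range} of a copy is the closed interval from its minimum to its maximum. The $L$ ranges are disjoint and appear in increasing order. If $c$ lies in none of them, then $(-\infty,Z',+\infty)$ has exactly one crossing at height $c$. If $c$ lies in the range of $Z+x\delta$, then all terms before this copy are less than $c$ and all terms after it are greater than $c$. In this case $(-\infty,Z',+\infty)$ and $(-\infty,Z+x\delta,+\infty)$ have the same number of crossings at height $c$.
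\end{proof}

As a warmup, start from the one-term sequence $(0)$ and apply the operation with $\delta=a,aL,\ldots,aL^{r-1}$ in turn. The result is $(0,a,2a,\ldots,(G-1)a)$, where $G=L^r$. Taking all slopes $a\in[G]$ and adding all offsets $c\in[G^2]$ gives Elekes's configuration: $G^3$ lines, each containing $G$ of the $2G^3$ points of $[G]\times[2G^2]$. The exponent is only $4/3$ because $G$ different slopes force the grid to have height about $G^2$. Our goal is to fit $G$ different shapes into a grid of height about $G^{1+\epsilon}$.

\section{Polynomial Slopes}\label{sect:slopes}

We now let the slope vary from stage to stage. Fix integers $d\ge 1$ and $L\ge 3$, and set
\[
W=2^dL.
\]
Let $r\ge1$ be the number of stages and let $G=L^r$. For a real polynomial $Q$ of degree at most $d$, define
\begin{align*}
Z_{r+1} &= (0),\\
Z_j &= Z_{j+1}\ast\delta_j, \quad\mbox{ where } \delta_j=Q(j)W^{r-j}, \qquad j=r,r-1,\ldots,1.
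\end{align*}
We write $F_Q$ for the final sequence $Z_1$, which has length $G$. If $x\in[G]$ has base-$L$ digits $x_1,\ldots,x_r$, most significant first, then
\begin{equation}\label{eqn:F}
F_Q(x)=\sum_{j=1}^r Q(j)\,x_j\,W^{r-j}.
\end{equation}
In particular, $F_P-F_{P'}=F_{P-P'}$.

The translations grow by a factor of about $W$ per stage, while only $L$ copies are made. This slack of $2^d$ absorbs the variation of $Q$, except near its roots. As a result the following bound depends neither on $r$ nor on the coefficients of $Q$.

\begin{theorem}\label{thm:cross}
For every $r$ and every nonzero real polynomial $Q$ of degree at most $d$,
\[
\chi(F_Q)\le 4L^{2d}.
\]
\end{theorem}

\begin{proof}
Call a stage $j\in\{1,\ldots,r\}$ \emph{bad} if $Q$ has a complex root $\rho$ with $j-1<\operatorname{Re}\rho\le j+1$, and \emph{good} otherwise. Each root makes at most two stages bad, so there are at most $2d$ bad stages.

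Let $j$ be good. Then $Q$ has no root in the real interval $[j,j+1]$, so $Q(j)$ and $Q(j+1)$ are nonzero and have the same sign. Every root $\rho$ also satisfies $|j-\rho|\ge1$. Hence, for each integer $u\ge1$,
\[
\frac{|Q(j+u)|}{|Q(j)|}=\prod_\rho\frac{|j+u-\rho|}{|j-\rho|}\le(1+u)^d\le 2^{du},
\]
where the product is over the roots with multiplicity. Since $W=2^dL$, this says that $|\delta_{j+u}|\le L^{-u}|\delta_j|$ for $1\le u\le r-j$. Therefore
\begin{equation}\label{eqn:dominate}
\spread(Z_{j+1})=(L-1)\sum_{u=1}^{r-j}|\delta_{j+u}| \le (L-1)|\delta_j|\sum_{u=1}^{r-j}L^{-u}<|\delta_j|.
\end{equation}

For $1\le j\le r+1$, let $\sigma_j$ be the sign of $Q(j)$, taken to be $+$ if $Q(j)=0$, and let $s_j=\chi^{\sigma_j}(Z_j)+2$. We have the following recurrence.
\begin{align*}
s_{r+1} &= 4, && \mbox{since $Z_{r+1}$ has a single term,}\\
s_j &\le L\,s_{j+1} && \mbox{for all $j$, by Lemma~\ref{lem:concat}(1),}\\
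s_j &\le s_{j+1} && \mbox{for good $j$, by $\sigma_j=\sigma_{j+1}$, (\ref{eqn:dominate}), and Lemma~\ref{lem:concat}(2).}
\end{align*}
The factor $L$ is paid at most $2d$ times, so $\chi(F_Q)\le s_1\le 4L^{2d}$.
\end{proof}

For an integer $K\ge1$, let $\mathcal{P}_K$ be the set of $K^{d+1}$ polynomials of degree at most $d$ with coefficients in $[K]$. Put
\begin{equation}\label{eqn:H}
H=(d+1)K\,r^d\,W^r,
\end{equation}
and note that $H\ge G$. To each pair $(P,c)\in\mathcal{P}_K\times[H]$ we associate the integer sequence
\[
Y_{P,c}=F_P+c.
\]

\begin{lemma}\label{lem:family}
The sequences $Y_{P,c}$ take values in $[2H]$. If $(P,c)\ne(P',c')$, then $Y_{P,c}-Y_{P',c'}$ has at most $4L^{2d}$ crossings at height $0$.
\end{lemma}

\begin{proof}
We have $0\le P(j)<(d+1)Kr^d$ for $1\le j\le r$, and $(L-1)\sum_{j=1}^rW^{r-j}<W^r$. By~(\ref{eqn:F}), $0\le F_P(x)<H$, which proves the first claim. If $P=P'$, the difference is a nonzero constant and has no crossings at height 0. Otherwise it equals $F_{P-P'}+(c-c')$, and Theorem~\ref{thm:cross} applies.
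\end{proof}

\section{Curves with Boundedly Many Intersections}\label{sect:intersecting}

Fix $d\ge1$ and $L\ge3$, and let $t=8L^{2d}$. Given $r$, set $G=L^r$ and $K=\ceil{G^{1/(d+1)}}$, and define $H$ by~(\ref{eqn:H}). Choose any $G$ polynomials from $\mathcal{P}_K$ and combine them with all offsets $c\in[H]$. By Lemmas~\ref{lem:family} and~\ref{lem:draw}, the resulting $GH$ sequences can be drawn as a $t$-intersecting family of curves. Each curve passes through $G$ points of the grid $[G]\times[2H]$.

Let $N_r=2GH$. The configuration has $N_r$ points, $N_r/2$ curves, and $N_rG/2$ incidences. Since $W^r=2^{dr}G=G^{1+d/\log L}$, we have
\[
N_r=\Theta(r^d\,G^{\alpha}), \qquad\mbox{where }\; \alpha=2+\frac{1}{d+1}+\frac{d}{\log L}.
\]

Now let $n$ be large and take the largest $r$ with $N_r\le n$. The ratio $N_{r+1}/N_r$ is bounded, so $N_r=\Theta(n)$. Also $r=O(\log n)$, and hence $G=\Omega(n^{1/\alpha}/\log^d n)$. Adding arbitrary points, and disjoint segments far from the grid, brings the numbers of points and curves up to exactly $n$. We have proved the following.

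\begin{theorem}\label{thm:intersecting}
Let $d\ge1$ and $L\ge3$ be integers, $t=8L^{2d}$, and $\alpha=2+\frac1{d+1}+\frac{d}{\log L}$. Then
\[
I_t(n,n)=\Omega\left(n^{1+1/\alpha}/\log^d n\right).
\]
\end{theorem}

Taking $d=1$ and $L=5$ gives $t=200$ and $\alpha<2.931$, so $I_{200}(n,n)=\Omega(n^{1.341})$. Taking $d\ge2$ and $L=2^{d^2}$ gives $\alpha<2+2/d$, and therefore
\[
I_t(n,n)=\Omega\left(n^{\frac32-\frac{1}{2d+2}}\right) \qquad\mbox{for all } t\ge 2^{2d^3+3}.
\]
In terms of $t$, the exponent is $3/2-O((\log t)^{-1/3})$.

\section{Curves with $k$ Degrees of Freedom}\label{sect:freedom}

The curves of Section~\ref{sect:intersecting} meet in few points, but many of them can pass through the same $k$ points. To repair this we split each grid point into a short vertical stack, and send each curve through a random point of the stack. This creates no new crossings, and the extra points cost just what Theorem~\ref{thm:PS} predicts.

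Fix $k\ge2$ and $\epsilon>0$. Let $d=\max\{2,\ceil{4/\epsilon}\}$ and $L=2^{d^2}$, so that $W^r=G^{1+1/d}$. Lines alone give $\Omega(m+n)$ incidences, by making either all the lines concurrent or all the points collinear. The first term of Theorem~\ref{thm:PS} is at most $m+n$ unless $n^{1/k}\le m\le n^2$. We may therefore assume that $m$ is in this range and that $n$ is large in terms of $k$ and $d$. Define
\[
\Gamma=(m^k/n)^{\frac1{2k-1}}.
\]
Then $1\le\Gamma\le n$, the first term of Theorem~\ref{thm:PS} equals $n\Gamma$, and
\begin{equation}\label{eqn:m}
m=\Gamma^{2-1/k}\,n^{1/k}.
\end{equation}
Our aim is to find at least $n\Gamma n^{-4/d}/L$ incidences. If $\Gamma n^{-4/d}<L$, then $n$ concurrent lines suffice. Otherwise let $G=L^r$ be the largest power of $L$ that is at most $\Gamma n^{-4/d}$. Note that $L\le G\le n$ and $r\le\log n$.

Let $K=\ceil{n^{1/(d+1)}}$ and define $H$ by~(\ref{eqn:H}). For large $n$ we have $(d+1)Kr^d\le n^{1/d}$, so
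\[
H\le n^{1/d}\,G^{1+1/d}\le G\,n^{2/d}.
\]
Let $w=\ceil{n/G}$, so that $w\le 2n/G$ and $w\le n\le|\mathcal{P}_K|$. Choose $w$ polynomials from $\mathcal{P}_K$, combine them with all offsets $c\in[G]$, and keep $n$ of the resulting sequences. Call these $Y_1,\ldots,Y_n$. For any $x$ and $y$, at most $w$ of them satisfy $Y_i(x)=y$, because the polynomial then determines the offset.

The height of the stacks is
\[
B=\left\lceil (w\,n^{1/d})^{1/k}\right\rceil\le 4\,n^{1/d}(n/G)^{1/k}.
\]
Choose $g_i(x)\in[B]$ uniformly and independently for all $i$ and all $x\in[G]$, and set
\[
\hat{Y}_i(x)=B\cdot Y_i(x)+g_i(x).
\]
We check the three properties that we need.

\paragraph{Number of points.}
By Lemma~\ref{lem:family}, the points $(x,\hat{Y}_i(x))$ all lie in the grid $\mathcal{G}=[G]\times[2HB]$. Using~(\ref{eqn:m}) and $G/\Gamma\le n^{-4/d}$,
\[
|\mathcal{G}|\le 8\,n^{3/d}\,G^{2-1/k}\,n^{1/k} = 8\,n^{3/d}\,(G/\Gamma)^{2-1/k}\,m\le 8\,n^{-1/d}\,m\le m.
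\]

\paragraph{Pairs of curves.}
Whenever $Y_i(x)-Y_{i'}(x)$ is nonzero, $\hat{Y}_i(x)-\hat{Y}_{i'}(x)$ is nonzero and has the same sign. Thus every crossing of $\hat{Y}_i-\hat{Y}_{i'}$ at height 0 is also a crossing of $Y_i-Y_{i'}$ at height 0. By Lemma~\ref{lem:family} there are at most $4L^{2d}$ of them, for every outcome of the random choices.

\paragraph{Sets of $k$ points.}
Fix points $(x_1,y_1),\ldots,(x_k,y_k)\in\mathcal{G}$ with distinct abscissas. If $\hat{Y}_i$ passes through all of them, then $Y_i(x_1)=\floor{y_1/B}$, which leaves at most $w$ candidates for $i$. A candidate must also satisfy $g_i(x_\ell)=y_\ell\bmod B$ for $\ell=1,\ldots,k$. This has probability $B^{-k}$, independently for different $i$. The probability that more than $2kd$ sequences pass through all $k$ points is therefore at most
\[
\binom{w}{2kd+1}B^{-k(2kd+1)}\le\left(\frac{w}{B^k}\right)^{2kd+1}\le n^{-2k-1/d}.
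\]
There are at most $m^k\le n^{2k}$ choices of the $k$ points. By the union bound, we can fix the $g_i$ so that at most $2kd$ sequences pass through each such $k$-tuple.

\medskip

Now draw $\hat{Y}_1,\ldots,\hat{Y}_n$ using Lemma~\ref{lem:draw}. The curves are $8L^{2d}$-intersecting. Consider any $k$ distinct points of the plane. If one of them has a non-integer abscissa, at most two curves contain it. Otherwise, a curve can contain all $k$ points only if they lie in $\mathcal{G}$ and have distinct abscissas, and then at most $2kd$ curves do so. The family thus has $k$ degrees of freedom and multiplicity type
\[
s=\max\{2kd,\;8L^{2d}\}.
\]
Each curve contains $G$ points of $\mathcal{G}$. After enlarging $\mathcal{G}$ to exactly $m$ points, the number of incidences is at least
\[
nG\ge n\Gamma n^{-4/d}/L\ge n\Gamma n^{-\epsilon}/L.
\]

\begin{theorem}\label{thm:freedom}
For every $k\ge2$ and $\epsilon>0$ there is a constant $s$ such that, for all $m,n\ge1$,
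\[
I_{k,s}(m,n)=\Omega\left(m^{\frac{k}{2k-1}}\,n^{\frac{2k-2}{2k-1}-\epsilon}+m+n\right).
\]
For $\epsilon\le1$ one can take $s=O(k/\epsilon)+2^{O(1/\epsilon^{3})}$, with absolute implied constants.
\end{theorem}

Letting $k$ grow gives the unbalanced form of Theorem~\ref{thm:intersecting}. For every $\epsilon>0$ there is a $t$ such that $I_t(m,n)=\Omega(m^{1/2}n^{1-\epsilon})$ for all $m\le n^2$. In this range Theorem~\ref{thm:PS} gives $I_t(m,n)=O(m^{1/2}n)$ for every fixed $t$.

\section{Conclusion and Open Problems}\label{sect:conclusion}

The exponents in the Pach-Sharir theorem are the best possible ones that depend only on the number of degrees of freedom. Any power saving must either deteriorate as the multiplicity type grows, or rely on further structure such as bounded algebraic degree. We end with three questions about fixed $t$ and $s$.

\begin{itemize}
\item How fast does the exponent of $I_t(n,n)$ approach $3/2$? Its distance from $3/2$ is at least $1/(4t+2)$ and at most $O((\log t)^{-1/3})$. We have not optimized the latter bound. However, the exponential dependence on $d$ in Theorem~\ref{thm:cross} is real: if $Q$ vanishes at $d$ stages, then $F_Q$ takes each of its values at least $L^d$ times. A distance that is polynomial in $1/t$ seems to require a different family of sequences.

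\item What is the least $t$ for which the exponent of $I_t(n,n)$ exceeds $4/3$? By~(\ref{eqn:ub}) and Theorem~\ref{thm:intersecting}, it lies between 2 and 200.

\item For fixed $k\ge3$ and $s$, what is the exact exponent of $I_{k,s}(n,n)$? Theorem~\ref{thm:freedom} determines its limit as $s\to\infty$, but does not say whether that limit is attained for some finite $s$.
\end{itemize}

\end{document}
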